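\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newcommand{\bbE}{\mathbb E}
\newcommand{\bbT}{\mathbb T}
\newcommand{\bbZ}{\mathbb Z}
\newcommand{\la}{\lambda}
\newcommand{\om}{\omega}
\newcommand{\eps}{\epsilon}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fc}{\mathfrak c}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cK}{\mathcal K}
\newcommand{\cO}{\mathcal O}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Av}{Av}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}

\begin{document}

\title{Kinetic limit and Fourier's law for a harmonic crystal with random masses between Langevin thermostats}
\author{Claude}
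\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the stationary state of a harmonic crystal of length $L$ in dimension $d\ge2$, with i.i.d. masses of standard deviation $\la$. Two opposite faces are coupled to Langevin thermostats, and there is no noise in the bulk. We prove that, as $\la\to0$, the Wigner distribution and the heat current are given by a stationary linear Boltzmann equation, whose boundary conditions describe the absorption, reflection and emission of phonons. The approximation is self-averaging and holds beyond the kinetic scale, up to $L=\la^{-2-a}$ for some $a>0$. For $\la^{-2}\ll L\le\la^{-2-a}$ it yields Fourier's law for the pinned crystal, with a linear temperature profile and an explicit conductivity. For the unpinned crystal the current is of order $(\la^2L)^{-d/(d+1)}$ if the faces are free, and is asymptotic to an explicit multiple of $(\la^2L)^{-(d+2)/(d+3)}$ if they are fixed.
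\end{abstract}

\section{Introduction}

A solid placed between two thermostats is expected to reach a state with a linear temperature profile and a heat current inversely proportional to its length. To derive this for a system whose bulk obeys Newton's equations is an old problem, see \cite{BLR}. The ordered harmonic crystal conducts ballistically \cite{RLL}, and the standard proofs of Fourier's law add a noise acting at every site \cite{BLL,BO}. The simplest Hamiltonian mechanism that scatters phonons is isotope disorder. In one dimension it leads to localization and to currents of order $L^{-1/2}$ or $L^{-3/2}$, see \cite{CL,V,AH}. In higher dimensions there are heuristic and numerical predictions \cite{CKR}.

Kinetic theory offers a route to this problem, provided that the thermostats can be included in the limit. The scattering of phonons by a point Langevin thermostat was computed in \cite{KORS}. Komorowski and Olla \cite{KO} combined it with scattering in the bulk, and derived a linear Boltzmann equation with an interface. Their bulk scattering is produced by a noise, and they point out that their method depends on its having independent increments in time. The later hydrodynamic limit with thermostats \cite{KO2} also keeps the noise.

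In the present paper the noise in the bulk is replaced by frozen random masses $m_x=1+\la\xi_x$. We consider the stationary state of a slab of length $L$, with thermostats at temperatures $T_0,T_1$ on its faces. Let $\tau=\la^2L$. We show, see Theorem \ref{main}, that the energy density of phonons of wave number $k$ at $x_1=Ly$ is approximated by the solution of
\begin{equation}\label{kin}
\partial_{k_1}\om(k)\,\partial_yW(y,k)=\pi\tau\,\om^3(k)\rho\,\big([W]-W\big)(y,k),\qquad 0<y<1,
\end{equation}
with the boundary conditions
\begin{equation}\label{bc}
\begin{aligned}
W(0,k)&=(1-\fg(k))W(0,k^*)+\fg(k)T_0,&&0<k_1<\pi,\\
W(1,k)&=(1-\fg(k))W(1,k^*)+\fg(k)T_1,&&-\pi<k_1<0.
\end{aligned}
\end{equation}
Here $\om$ is the dispersion relation, $\rho$ is the density of states, $[W]$ is the average over the level set of $\om$ through $k$, and $k^*$ is the reflected wave number. The probability of absorption $\fg$ is given in \eqref{Rg}. The error is a power of $\la$, and the estimate holds for $\tau$ as large as $\la^{-a}$. We can therefore let $\tau\to\infty$ together with $\la\to0$. For the pinned crystal the current then satisfies
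$$
j_\la\sim\frac{\kappa}{\la^2}\,\frac{T_0-T_1}{L},
$$
with an explicit $\kappa$, and the temperature profile is linear. For the unpinned crystal we obtain the anomalous laws stated in the abstract, see Theorem \ref{fourier}.

In dimension three, the predictions of \cite{CKR} are $L^{-1}$ for the pinned crystal, $L^{-3/4}$ for the unpinned one with free faces, and $L^{-1}$ for the unpinned one with fixed faces. In our regime the first two hold, while the third is replaced by $L^{-5/6}$. The reason is that the resistance of the contacts is added to that of the bulk, so it suppresses long waves less than was assumed there. We stress that our limit is a joint one. We do not treat $L\to\infty$ at fixed $\la$, which is the setting of \cite{CKR}, and the exponent $a$ is small.

The argument goes as follows. The stationary covariance is an integral, over real frequencies, of a product of two resolvents whose only damping is at the boundary. We never estimate these resolvents. We add a small damping in the bulk and discard a small set of frequencies. Both operations decrease the covariance matrix. At equal temperatures the true covariance is the Gibbs one, so the error is bounded by the energy that has been lost, and this can be read off from the kinetic equation. The damped resolvent is bounded, as an operator, in terms of the ordered crystal. This bound closes the equations for its first two moments. The boundary conditions \eqref{bc} then come from the method of images, once the interference between different images is shown to cancel.

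In infinite space, the kinetic limit with frozen disorder was obtained by diagrammatic expansions in \cite{EY} for the Schr\"odinger equation, and in \cite{LS} for the crystal with random masses in $d=3$. Diffusion beyond the kinetic time was proved for the Anderson model in \cite{ESY}, and without expansions by Black, Drogin and Hern\'andez \cite{BDH}. Our treatment of the bulk follows the scheme of \cite{BDH}: an $\ell^4$ bound on the resolvent controls its variance, and this closes a self-consistent equation and the $T$-equation of \cite{EKYY}. Estimates of the potential between square roots of the free resolvent also appear in \cite{BDH}, and go back to \cite{SSW}. What has to be added here is the dissipative boundary, the loss of translation invariance that it causes, and the passage to the undamped stationary state. The preprints \cite{OA1,OA2} address the spectral type of the Anderson model at fixed disorder, and we do not use them. A classical analogue of our result is Fick's law for the dilute Lorentz gas \cite{BNPP}. We know of no published derivation of \eqref{kin}--\eqref{bc}, or of Fourier's law, for the stationary state of a crystal with random masses and no bulk noise.

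Section \ref{sec2} contains the model and the results. In Section \ref{sec3} we study the kinetic equation and deduce Theorem \ref{fourier} from Theorem \ref{main}. Section \ref{sec4} reduces Theorem \ref{main} to a statement at a fixed frequency, which is proved in Section \ref{sec5}. The deterministic estimates are collected in Appendices \ref{appA} and \ref{appB}.

\section{Preliminaries and statement of the main results}\label{sec2}

\subsection{Basic notation}

Let $d\ge2$, and let $\bbT$ be $[-\pi,\pi]$ with the endpoints identified. The measures $dk$ on $\bbT^d$ and $dk'$ on $\bbT^{d-1}$ have total mass one. We write $k=(k_1,k')$, $x=(x_1,x')$, $k^*=(-k_1,k')$ and
$$
e(k):=\sum_{j=1}^d(2-2\cos k_j),\qquad e(k'):=\sum_{j=2}^d(2-2\cos k_j),\qquad v:=\sin k_1 .
$$
Let $\rho$ be the density of the law of $e(k)$. It is the $d$-fold convolution of the arcsine density on $(0,4)$, so it belongs to $L^{3/2}$ and is positive on $(0,4d)$. Given $\eps\in(0,4d)$, put $t=t(k'):=\eps-e(k')$. When $0<t<4$, define $\theta_0\in(0,\pi)$ by $2-2\cos\theta_0=t$. The average over the shell $\{e(k)=\eps\}$ is
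\begin{equation}\label{shell}
[f]:=\frac1{\pi\rho(\eps)}\int_{0<t<4}\frac{f(\theta_0,k')+f(-\theta_0,k')}{4\sin\theta_0}\,dk'.
\end{equation}
Thus $\int f\,dk=\int\rho\,[f]\,d\eps$. We let $D(\eps):=[v^2]$. The scalar product in $\ell^2$ is $(f,f')$, and $\|\cdot\|$ is the $\ell^2$ norm or the operator norm.

\subsection{Harmonic crystal with random masses and Langevin thermostats}

Let $\Lambda=\{1,\dots,L\}\times(\bbZ/N\bbZ)^{d-1}$, and let $\Delta$ be its graph Laplacian. Denote by $P_0$ and $P_1$ the projections on the faces $\{x_1=1\}$ and $\{x_1=L\}$, and let $P=P_0+P_1$. The matrix of force constants is
$$
H:=\om_0^2-\Delta+\mu P,\qquad \om_0\ge0,\quad\mu\in\{0,1\}.
$$
The crystal is pinned if $\om_0>0$. Its faces are free if $\mu=0$ and fixed if $\mu=1$. The dispersion relation is $\om(k)=(\om_0^2+e(k))^{1/2}$.

The masses form the diagonal matrix $m=1+\la\xi$. The $\xi_x$ are i.i.d. and bounded, with mean zero and variance one, and $\bbE$ is the expectation over them. Binary isotopes are allowed. Given $\gamma>0$ and $T_0,T_1\ge0$, the dynamics is
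\begin{equation}\label{dyn}
m\,d\dot q=-(Hq+\gamma P\dot q)\,dt+\sum_{\iota=0,1}\sqrt{2\gamma T_\iota}\,P_\iota\,dw,
\end{equation}
where the $w_x$ are independent standard Brownian motions. For each choice of masses the process $(H^{1/2}q,m^{1/2}\dot q)$ has a unique stationary law, see Section \ref{sec43}. We denote the expectation in this law by $\langle\cdot\rangle$.

\subsection{Wigner distribution, temperature and current}

The wave function is $\psi=H^{1/2}q+im^{1/2}\dot q$, and the energy is $\|\psi\|^2/2$. For $\varphi\in C^1[0,1]$ and $n\in\bbZ^d$, define the Wigner distribution and the temperature profile by
$$
W_\la(\varphi,n):=\frac1{2|\Lambda|}\sum_x\varphi\Big(\frac{x_1}L\Big)\langle\psi_{x+n}\bar\psi_x\rangle,\qquad
\Theta_\la(\varphi):=\frac1{|\Lambda|}\sum_x\varphi\Big(\frac{x_1}L\Big)\langle m_x\dot q_x^2\rangle .
$$
Here and below, terms with $x+n\notin\Lambda$ are set to zero. The current per unit area is
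$$
j_\la:=-\frac1{N^{d-1}}\sum_{x:\,x_1=l}\big\langle(q_{x+e_1}-q_x)\dot q_x\big\rangle,\qquad e_1=(1,0,\dots,0).
$$
By stationarity it does not depend on $l\in\{1,\dots,L-1\}$. All three quantities are functions of the masses.

\subsection{Kinetic equation}

Let $\Gamma:=\gamma\om(k)$. The contact resistance and the probability of absorption are
\begin{equation}\label{Rg}
R(k):=\frac1{2\Gamma}\begin{cases}2-2\cos k_1+\Gamma^2,&\mu=0,\\ 1+\Gamma^2,&\mu=1,\end{cases}
\qquad\quad\fg(k):=\frac{2|v|}{R(k)+|v|}.
\end{equation}
Since $R\ge|v|$, we have $\fg\in[0,1]$. In \eqref{kin}, both $\rho$ and $[\,\cdot\,]$ are taken at $\eps=e(k)$. The problem \eqref{kin}--\eqref{bc} has a unique bounded solution $W^\tau$, see Section \ref{sec3}. We let
$$
W^\tau(\varphi,n):=\int_0^1\!\!\int\varphi(y)e^{ik\cdot n}W^\tau(y,k)\,dk\,dy,\qquad
j^\tau:=\int_0^1\!\!\int\frac{v}{\om(k)}W^\tau(y,k)\,dk\,dy .
$$

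\subsection{Statement of the main results}

\begin{thm}\label{main}
There exists $a=a(d)>0$ with the following property. For any $\varphi\in C^1[0,1]$ and $n\in\bbZ^d$ there is a constant $C$ such that, if $\la$ is small enough and
\begin{equation}\label{sizes}
\la^{-2+a}\le L\le\la^{-2-a},\qquad L\le N\le\exp(\la^{-a}),
\end{equation}
then, with $\tau=\la^2L$,
$$
\bbE\big|W_\la(\varphi,n)-W^\tau(\varphi,n)\big|+\bbE\big|\Theta_\la(\varphi)-W^\tau(\varphi,0)\big|+\bbE\big|j_\la-j^\tau\big|\le C\la^{2a}.
$$
\end{thm}

For fixed $\tau$ this is the kinetic limit. The next result concerns crystals much longer than the mean free path.

\begin{thm}\label{fourier}
Suppose that $\la\to0$, that \eqref{sizes} holds, and that $\tau=\la^2L\to\infty$. Then the following limits hold in $L^1$ with respect to the masses.
\begin{itemize}
\item[(i)] Let $T(y)=T_0+(T_1-T_0)y$. Then $\Theta_\la(\varphi)\to\int_0^1\varphi T\,dy$ and $W_\la(\varphi,n)\to1_{n=0}\int_0^1\varphi T\,dy$.
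\item[(ii)] (Fourier's law.) If $\om_0>0$, then
$$
\la^2L\,j_\la\to\kappa\,(T_0-T_1),\qquad\kappa:=\frac1\pi\int_0^{4d}\frac{D(\eps)\,d\eps}{(\om_0^2+\eps)^{5/2}} .
$$
\item[(iii)] If $\om_0=0$ and $\mu=1$, then, with $c_d:=|S^{d-1}|/(2(2\pi)^d)$,
$$
(\la^2L)^{\frac{d+2}{d+3}}\,j_\la\to\frac{2(\pi\gamma c_d)^{1/(d+3)}}{d(d+3)\sin\frac\pi{d+3}}\,(T_0-T_1).
$$
\item[(iv)] If $\om_0=0$, $\mu=0$ and $T_0>T_1$, then $j_\la/j^\tau\to1$, and $\tau^{d/(d+1)}j^\tau$ stays between two positive constants.
\end{itemize}
\end{thm}

\section{The stationary kinetic equation}\label{sec3}

\subsection{Solution along characteristics}

Equation \eqref{kin} does not couple different shells. Fix $\eps$ with $\rho(\eps)<\infty$ and let $\nu:=\pi\tau\om^4\rho$. For $\chi\ge0$ and a bounded source $S$, consider
\begin{equation}\label{kin2}
v\partial_yW+(\nu+\chi)W=\nu[W]+S
\end{equation}
with the conditions \eqref{bc}. We allow $T_0,T_1$ to be bounded functions of $k$, even in $k_1$. The case $\chi=0$, $S=0$ is \eqref{kin}. Write $W=W_e+vW_o$, with $W_e,W_o$ even in $k_1$. Since $R=|v|(2-\fg)/\fg$, the conditions \eqref{bc} become
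\begin{equation}\label{bc2}
W_e(0)+RW_o(0)=T_0,\qquad W_e(1)-RW_o(1)=T_1 .
\end{equation}

The images of $y\in(0,1)$ are $y_j=j+y$ for even $j$, and $y_j=j+1-y$ for odd $j$. Let $\alpha:=(\nu+\chi)/|v|$ and
\begin{equation}\label{BK}
\begin{aligned}
B(y,k)&:=\fg\sum_{j\ge0,\ (-1)^jv>0}(1-\fg)^je^{-\alpha y_j},\\
\cK(y,y',k)&:=\frac\nu{|v|}\sum_{j:\ v(y-y'_j)>0}(1-\fg)^{|j|}e^{-\alpha|y-y'_j|}.
\end{aligned}
\end{equation}
Follow a characteristic backwards through its reflections. For $T_0=1$, $T_1=0$, $S=0$, the problem is then equivalent to
\begin{equation}\label{mild}
W(y,k)=B(y,k)+\int_0^1\cK(y,y',k)\,[W](y')\,dy'.
\end{equation}
For general data, $B$ is replaced by a bounded function, which is non-negative if $T_0,T_1,S\ge0$. A path longer than $1$ has been reflected at least once, so
\begin{equation}\label{mass}
\int_0^1\cK\,dy'\le\min\Big\{1-\fg e^{-\alpha},\ \frac\nu{\nu+\chi}\Big\}.
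\end{equation}
Hence $[\cK]$ defines a strict contraction of $L^\infty(0,1)$. This gives existence and uniqueness of bounded solutions, and the comparison principle: $W\ge0$ if $T_0,T_1,S\ge0$. Note also that $[\cK]$ is symmetric in $(y,y')$.

Denote by $W^{(\chi)}$ the solution of \eqref{mild}. By comparison, $0\le W^{(\chi)}\le1$, and by linearity $W^\tau=T_1+(T_0-T_1)W^{(0)}$.

\begin{lemma}\label{lmkin}
Let $R_-$ and $R_+$ be the infimum and supremum of $R$ on the shell. The flux $J:=[vW^{(0)}]$ does not depend on $y$, and
\begin{gather}
\frac D{\nu+2R_+}\le J\le\frac D{\nu+2R_-},\qquad\big|W^{(0)}-(1-y)\big|\le\frac{1+R_+}\nu,\label{flux}\\
0\le W^{(0)}-W^{(\chi)}\le\frac{2\chi}D\Big(\nu+\frac1\nu+R_+\Big).\label{damp}
\end{gather}
\end{lemma}

\begin{proof}
Let $W=W^{(0)}$. Averaging \eqref{kin2} against $1$ and $v$ shows that $J=[v^2W_o]$ is constant and that $\partial_y[v^2W_e]=-\nu J$. By \eqref{bc2},
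$$
\nu J=D-[v^2RW_o(0)]-[v^2RW_o(1)].
$$
From \eqref{bc} and $0\le W\le1$ we get $W_o(0),W_o(1)\ge0$. So each of the last two averages lies between $R_-J$ and $R_+J$, which gives the bounds on $J$.

The function $1-y+v/\nu$ solves \eqref{kin2} with $\chi=0$, $S=0$ and boundary data $1+R/\nu$, $-R/\nu$. Comparison gives the second part of \eqref{flux}.

Finally, let $\Phi_0=(\nu+1/\nu+R_+)/D$ and
$$
\Phi:=\Phi_0-\frac\nu{2D}\Big(y-\frac12\Big)^2+\frac vD\Big(y-\frac12\Big)-\frac{v^2}{D\nu}\le2\Phi_0 .
$$
It satisfies $v\partial_y\Phi+\nu(\Phi-[\Phi])=1$, and its boundary data \eqref{bc2} are non-negative. The difference $W^{(0)}-W^{(\chi)}$ satisfies the same equation with source $\chi W^{(\chi)}\in[0,\chi]$ and zero boundary data. It therefore lies between $0$ and $\chi\Phi$.
\end{proof}

\subsection{Proof of Theorem \ref{fourier}}

Since $\tau\la^{2a}\le\la^a\to0$, Theorem \ref{main} allows us to replace the microscopic quantities by the kinetic ones. As $\tau\to\infty$, we have $\nu\to\infty$ on almost every shell. Part (i) follows from \eqref{flux} and dominated convergence. Next, \eqref{flux} gives
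\begin{equation}\label{jtau}
j^\tau=(T_0-T_1)\int_0^{4d}\frac{\rho D}{\pi\tau\om^4\rho+2\tilde R}\,\frac{d\eps}\om,\qquad R_-\le\tilde R\le R_+ .
\end{equation}
Part (ii) follows by dominated convergence.

Now let $\om_0=0$, so that $d\eps/\om=2\,d\om$. Frequencies bounded away from zero contribute at most $C/\tau$ to \eqref{jtau}. As $\om\to0$, we have $\rho\sim c_d\om^{d-2}$ and $D\sim\om^2/d$. If $\mu=1$, then $2\tilde R=\gamma\om+(\gamma\om)^{-1}$ exactly, and the integral is asymptotic to
$$
\frac{2\gamma c_d}d\int_0^\infty\frac{\om^{d+1}\,d\om}{1+\pi\gamma c_d\tau\om^{d+3}} .
$$
Its evaluation gives (iii). If $\mu=0$, then $\gamma\om\le2\tilde R\le(\gamma+\gamma^{-1})\om$. The integral is then comparable with $\int_0^\infty\om^{d-1}(1+\tau\om^{d+1})^{-1}d\om$, and (iv) follows. \qed

\section{Laplace transform of the dynamics}\label{sec4}

\subsection{Scales and regular energies}

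From now on we assume \eqref{sizes} and set
$$
\delta:=\la^{6a},\qquad\eta_0:=\la^2\delta^{-4},\qquad\eta_*:=\la^2\delta^{d+5},\qquad\ell:=\la^{-1/2}.
$$
We write $f\preceq g$, or $f=O(g)$, if $|f|\le C\delta^{-C}g$. Constants $C,c>0$ may change from line to line. Those appearing as exponents depend only on $d$, and in particular not on $a$. We take $a$ so small that each of the finitely many errors $\delta^{-C}\la^c$ met below is smaller than $\delta$. Logarithms of $\la$ are absorbed in $\delta^{-1}$, and $L\preceq\la^{-2}\preceq L$.

Let $\Av$ be the average over $k'\in(2\pi\bbZ/N)^{d-1}\cap\bbT^{d-1}$, and let
$$
\fc(k'):=2-\frac12\Big(\eps-\sum_{j\ge3}(2-2\cos k_j)\Big),\qquad\Psi(k'):=|t|^{-3/4}+|4-t|^{-3/4}+|\fc|^{-3/4}.
$$
Let $-\Delta_D:=-\Delta+P$ be the Dirichlet Laplacian, and define the positive matrix
$$
\Pi:=\big|-\Delta_D-\eps-i\eta_0\big|^{-1}.
$$
For $1\le l\le L$, let $1_l$ be the projection on the layer $\{x_1=l\}$, and $\operatorname{dist}(l):=\min\{l,L+1-l\}$.

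\begin{lemma}\label{lmreg}
There is a set $\cE\subset[\delta,4d-\delta]$, whose complement in $[0,4d]$ has measure at most $C\delta$, such that for $\eps\in\cE$
\begin{gather}
\Av\Psi+\int\Psi\,dk'\le\delta^{-1},\qquad\Pi_{xx}\le C\delta^{-1}\log\la^{-1},\label{reg1}\\
\|1_l\Pi^{1/2}\|^2\preceq\operatorname{dist}(l)^2,\qquad\|\Pi^{1/2}f\|_{\ell^4}^4\preceq\la^{-2+c}\|f\|^4.\label{reg2}
\end{gather}
\end{lemma}

The proof is in Appendix \ref{appA}. For $\eps\in\cE$ we also have
\begin{equation}\label{rho}
c\delta^d\le\rho D\le\rho\le C\delta^{-1}.
\end{equation}
The upper bound follows from \eqref{reg1}. For the lower bound, restrict \eqref{shell} to those $k'$ for which every $2-2\cos k_j$ is within $\delta/(2d^2)$ of $\eps/d$. This set has measure at least $c\delta^{d-1}$, and on it $\sin\theta_0\ge c\delta^{1/2}$.

\subsection{The damped resolvent}

Fix $\eps\in\cE$ and let
$$
\om=(\om_0^2+\eps)^{1/2},\quad\Gamma=\gamma\om,\quad\eta=2\om\eta_*,\quad\beta=1-\mu+i\Gamma,\quad\sigma=-\la\om^2,\quad V=\sigma\xi .
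$$
Then $\Gamma^{-1}\preceq1$ and $\la^2\preceq\eta\preceq\la^2$. For $\im z>0$, define $\theta(z)$ by $2-2\cos\theta=z$, $\im\theta>0$, $0<\re\theta<\pi$. Let
$$
\fm:=\int\frac{i\,dk'}{2\sin\theta(t+i0)} .
$$
By \eqref{shell} and \eqref{reg1}, $\im\fm=\pi\rho$ and $\fm=O(1)$. The random resolvent and its deterministic approximation are
$$
G:=(-\Delta_D+V-\eps-i\eta-\beta P)^{-1},\qquad M:=(-\Delta_D-\sigma^2\fm-\eps-i\eta-\beta P)^{-1}.
$$
We also let $Q:=\Gamma GP_0G^*$. We measure vectors $f$, test matrices $F$ and resolvents $X$ by
$$
\|f\|_\Pi:=\|\Pi^{1/2}f\|,\qquad\|F\|_\Pi:=\|\Pi^{1/2}F\Pi^{1/2}\|,\qquad\|X\|_*:=\|\Pi^{-1/2}X\Pi^{-1/2}\| .
$$
Clearly $|(f,Xf')|\le\|X\|_*\|f\|_\Pi\|f'\|_\Pi$ and $\|XFX'\|_*\le\|X\|_*\|F\|_\Pi\|X'\|_*$. Let $\delta_x$ be the unit vector at $x$. From $\|\Pi\|\le\eta_0^{-1}$ and Lemma \ref{lmreg},
\begin{equation}\label{norms}
\|\delta_x\|_\Pi+\|P\|_\Pi\preceq1,\qquad\|F\|_\Pi\le\la^{-2}\|F\|,\qquad\|Xf\|\le\la^{-1}\|X\|_*\|f\|_\Pi .
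\end{equation}

\begin{lemma}\label{lmapr}
We have $\|M\|_*\preceq1$. The event $\cO:=\{\|V\|_\Pi\le1/4\}$ has probability at least $1-e^{-1/\delta}$, and on it $\|G\|_*\preceq1$. This bound persists if one entry of $V$ is replaced by any real number of size at most $C\la$.
\end{lemma}

Outside $\cO$ every quantity below is bounded by a power of $|\Lambda|/\la$, since $\|G\|\le\eta^{-1}$. By \eqref{sizes} the complement of $\cO$ therefore contributes less than any power of $\la$ to every expectation. We shall not mention it again.

\begin{thm}\label{fixed}
Let $\eps\in\cE$ and $\chi=L\eta$. Then, uniformly in $\eps$,
$$
\bbE\bigg|\frac1{\pi|\Lambda|}\sum_x\varphi\Big(\frac{x_1}L\Big)Q_{x+n,x}-\rho\int_0^1\varphi(y)\big[e^{ik\cdot n}W^{(\chi)}(y,k)\big]dy\bigg|\preceq\la^c .
$$
\end{thm}

Both results are proved in Section \ref{sec5}.

\subsection{Proof of Theorem \ref{main}}\label{sec43}

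\subsubsection*{The stationary covariance}

The vector $Z=(H^{1/2}q,m^{1/2}\dot q)$ takes values in $\operatorname{Ran}H\times\mathbb R^\Lambda$. It solves
$$
dZ=\mathcal AZ\,dt+\sum_\iota\sqrt{T_\iota}\,\mathcal B_\iota\,dw,\qquad\mathcal B_\iota=\big(0,\sqrt{2\gamma}\,m^{-1/2}P_\iota\big),
$$
where $\mathcal A+\mathcal A^T=-\sum_\iota\mathcal B_\iota\mathcal B_\iota^T$. Suppose that $\mathcal AZ=i\om Z$ with $\om$ real. Then $u=m^{-1/2}Z_2$ satisfies $Pu=0$ and $(H-\om^2m)u=0$. Solving layer by layer gives $u=0$, and then $Z=0$. So $e^{t\mathcal A}$ decays exponentially. The stationary law is thus unique, and is centered Gaussian with covariance $\cC=T_0\cC_0+T_1\cC_1$, where
\begin{equation}\label{sum}
\cC_\iota=\int_0^\infty e^{t\mathcal A}\mathcal B_\iota\mathcal B_\iota^Te^{t\mathcal A^T}dt,\qquad\cC_0+\cC_1=I .
\end{equation}
Each of $W_\la(\varphi,n)$, $\Theta_\la(\varphi)$ and $j_\la$ has the form $|\Lambda|^{-1}\Tr(A\cC)$ with $\|A\|\le C$. For the current we average over $l$ and use $\sum_x|q_{x+e_1}-q_x|^2\le\|H^{1/2}q\|^2$.

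For $\om\in\mathbb R$ let $s=\om+i\eta_*$. Taking the Laplace transform of \eqref{dyn},
$$
X_\iota(\om):=\int_0^\infty e^{ist}e^{t\mathcal A}\mathcal B_\iota\,dt=\sqrt{2\gamma}\,\big(H^{1/2}\cG P_\iota,\ -is\,m^{1/2}\cG P_\iota\big),
$$
where $\cG:=(H-s^2m-i\gamma sP)^{-1}$. Note that $X_\iota(-\om)=\overline{X_\iota(\om)}$ and $\|X_\iota\|\le C/\eta_*$. Define
$$
\cC_\iota':=\frac1{2\pi}\int_{\{\om:\ \om^2-\om_0^2\in\cE\}}X_\iota(\om)X_\iota(\om)^*\,d\om .
$$
By the Plancherel identity, the integral over all $\om$ is the one in \eqref{sum} with an additional factor $e^{-2\eta_*t}$. Hence $0\le\cC_\iota'\le\cC_\iota$, and
\begin{equation}\label{defect}
|\Tr A(\cC_\iota-\cC'_\iota)|\le\|A\|\Tr(I-\cC_0'-\cC_1')\le\|A\|\big(2|\Lambda|-\Tr\cC_0'-\Tr\cC_1'\big).
\end{equation}

\subsubsection*{The observables for $\cC_0'$}

Let $\om>0$ and $\eps=\om^2-\om_0^2\in\cE$. We have
$$
\cG^{-1}-G^{-1}=\eta_*^2m-2i\om\eta_*\la\xi+\gamma\eta_*P ,
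$$
and the norm $\|\cdot\|_\Pi$ of this matrix is $O(\la)$ by \eqref{norms}. So $\|\cG-G\|_*\preceq\la$ on $\cO$. In the Hilbert--Schmidt norm this gives
$$
\|\cG P_0\|_{\rm HS}^2\preceq|\Lambda|,\qquad\|(\cG-G)P_0\|^2_{\rm HS}+\|P\cG P_0\|_{\rm HS}^2\preceq\la^2|\Lambda| .
$$
Moreover, $(H-\om^2)\cG P_0=P_0+(s^2m-\om^2+i\gamma sP)\cG P_0$. Multiplying by $(H^{1/2}+\om)^{-1}$, we get $\|(H^{1/2}-\om)\cG P_0\|^2_{\rm HS}\preceq\la^2|\Lambda|$.

Consequently, up to errors of Hilbert--Schmidt norm $O(\la|\Lambda|^{1/2})$, we can replace $\cG P_0$ by $GP_0$, $H^{1/2}$ and $s$ by $\om$, and $m$ by $1$. In particular, the transform $\sqrt{2\gamma}(H^{1/2}+sm^{1/2})\cG P_0$ of the wave function becomes $2\om\sqrt{2\gamma}\,GP_0$ at frequency $\om$, and $0$ at frequency $-\om$. Using $d\eps=2\om\,d\om$, we find that the values of the three observables for $\cC'_0$ are, up to $O(\la)$ in $L^1$,
$$
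\int_\cE\frac{d\eps}{\pi|\Lambda|}\sum_x\varphi\Big(\frac{x_1}L\Big)Q_{x+n,x},\qquad
\int_\cE\frac{d\eps}{\pi|\Lambda|}\sum_x\varphi\Big(\frac{x_1}L\Big)Q_{xx},\qquad
\int_\cE\frac{d\eps}{\pi\om|\Lambda|}\sum_x\im Q_{x+e_1,x}.
$$

We apply Theorem \ref{fixed} to these expressions. By \eqref{rho} and $\om^2\ge\delta$, we have $(\nu+1/\nu+R_+)/D\le C\delta^{-d-3}$ on $\cE$. Also $\chi\le C\delta^{d+4}$. So \eqref{damp} lets us replace $W^{(\chi)}$ by $W^{(0)}$, with an error at most $C\delta$. The missing shells contribute at most $C\int_{\cE^c}\rho\,d\eps\le C\delta^{1/3}$, since $\rho\in L^{3/2}$ and $|v|\le\om$.

Thus the observables for $\cC_0'$ are within $C\delta^{1/3}$, in $L^1$, of their kinetic values for $(T_0,T_1)=(1,0)$. By reflection, the same holds for $\cC_1'$ and $(T_0,T_1)=(0,1)$.

\subsubsection*{The sum rule}

The Wigner functional with $\varphi=1$ and $n=0$ is the trace divided by $2|\Lambda|$. The two kinetic solutions add up to $1$. So the expectation of the right hand side of \eqref{defect} is at most $C\delta^{1/3}|\Lambda|$, and we can replace $\cC_\iota'$ by $\cC_\iota$. Since $\delta^{1/3}=\la^{2a}$, the theorem follows. \qed

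\section{Moments of the random resolvent}\label{sec5}

Throughout this section $\eps\in\cE$ is fixed. We need the following properties of $M$, which are proved in Appendix \ref{appB}.

\begin{prop}\label{propM}
We have
\begin{gather}
|M_{xx}-\fm|\preceq\la^c\quad\text{if }\operatorname{dist}(x_1)\ge\ell,\label{M1}\\
\sum_{w_1}\Big|\sum_{w'}M_{xw}M_{wx}\Big|\preceq\la^{-2+c}\quad\text{for all }x.\label{M2}
\end{gather}
Let $B$ and $\cK$ be given by \eqref{BK} with $\chi=L\eta$. Then, with $x_1=\lceil Ly\rceil$ and $w_1=\lceil Ly'\rceil$,
\begin{gather}
\int_0^1\!\!\int_0^1\Big|L\sigma^2\sum_{w'}M_{x+n,w}\overline{M_{xw}}-\big[e^{ik\cdot n}\cK(y,y',k)\big]\Big|\,dy\,dy'\preceq\la^c,\label{M3}\\
\int_0^1\Big|\Gamma(MP_0M^*)_{x+n,x}-\pi\rho\big[e^{ik\cdot n}B(y,k)\big]\Big|\,dy\preceq\la^c.\label{M4}
\end{gather}
\end{prop}

The proofs of \eqref{M1}, \eqref{M2} and Lemma \ref{lmapr} use only the bound $|\sigma|\le C\la$. They hold uniformly for $\sigma\in[-\la\om^2,0]$, with the other parameters unchanged.

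\subsection{Proof of Lemma \ref{lmapr}}

We use the matrix Hoeffding inequality \cite[Theorem 1.3]{Tropp}. It states that if $X_w$ are independent, centered, self-adjoint $p\times p$ matrices, and $X_w^2\le A_w^2$ with $A_w$ deterministic, then
$$
\mathbb P\Big(\Big\|\sum_wX_w\Big\|\ge u\Big)\le2p\exp\Big(-\frac{u^2}{8\|\sum_wA_w^2\|}\Big).
$$
Take $X_w=V_w\Pi^{1/2}\delta_w\delta_w^T\Pi^{1/2}$. By \eqref{reg1},
$$
\Big\|\sum_wA_w^2\Big\|\le C\la^2\max_w\Pi_{ww}\,\|\Pi\|\le C\delta^3\log\la^{-1}\le\delta^2 .
$$
Together with \eqref{sizes}, this gives the bound on $\mathbb P(\cO)$. Changing one entry of $V$ changes $\|V\|_\Pi$ by $O(\la)$. It remains to bound $G$ when $\|V\|_\Pi\le1/2$.

Let $G_0=(-\Delta_D+V-\eps-i\eta_0)^{-1}$. The matrix $\Pi^{1/2}G_0^{-1}\Pi^{1/2}$ is the sum of a unitary matrix and of $\Pi^{1/2}V\Pi^{1/2}$. Hence $\|G_0\|_*\le2$. We have $G^{-1}=G_0^{-1}-E$ with $E=\beta P+i(\eta-\eta_0)$, so
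\begin{equation}\label{res2}
G=G_0+G_0(E+EGE)G_0 .
\end{equation}
Let $Y=\eta+\Gamma P$. Both $E$ and $Y$ are diagonal, $|E_{xx}|\preceq Y_{xx}$, and $\|Y\|_\Pi\preceq1$ by \eqref{norms}. For $u=GY^{1/2}f$ we have
$$
\|Y^{1/2}u\|^2\le-\im(u,G^{-1}u)\le\|Y^{1/2}u\|\,\|f\| .
$$
Thus $\|Y^{1/2}GY^{1/2}\|\le1$, and $\|E+EGE\|_\Pi\preceq1$. Now \eqref{res2} gives $\|G\|_*\preceq1$. The proof for $M$ is the same, with $V=0$ and with $\sigma^2\fm$ added to $E$, since $\im\fm\ge0$. \qed

\subsection{The first moment}

We use two standard facts. The first is the Efron--Stein inequality \cite[Section 3.1]{BLM}: $\Var X\le\sum_w\bbE|X-X^{(w)}|^2$ whenever $X^{(w)}$ does not depend on $\xi_w$. The second follows from Taylor's formula. If $\phi$ is a smooth function of $V$, and $\partial_w=\partial/\partial V_w$, then
\begin{equation}\label{ibp}
\big|\bbE\,V_w\phi-\sigma^2\,\bbE\,\partial_w\phi\big|\le C\la^3\,\bbE\sup_{|V_w|\le C\la}|\partial_w^2\phi| .
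\end{equation}

\begin{prop}\label{local}
If $\|f\|_\Pi,\|f'\|_\Pi\le1$, then $\bbE|(f,(G-M)f')|\preceq\la^c$. In particular, $\bbE|G_{ww}-\fm|\preceq\la^c$ if $\operatorname{dist}(w_1)\ge\ell$.
\end{prop}

\begin{proof}
Let $G^{(w)}$ be the resolvent with $V_w$ set to zero. Then
$$
(f,(G-G^{(w)})f')=-V_w\overline{(G^*f)_w}\,(G^{(w)}f')_w,\qquad(G^{(w)}f')_w=(1+V_wG^{(w)}_{ww})(Gf')_w .
$$
On $\cO$ the factor $1+V_wG^{(w)}_{ww}$ is $1+O(\la)$. By the Efron--Stein inequality, \eqref{reg2} and Lemma \ref{lmapr},
\begin{equation}\label{var}
\Var(f,Gf')\preceq\la^2\,\bbE\,\|G^*f\|_{\ell^4}^2\|Gf'\|_{\ell^4}^2\preceq\la^c .
\end{equation}

For the mean we start from
\begin{equation}\label{res}
G-M=-M(V+\sigma^2\fm)G .
\end{equation}
Apply \eqref{ibp} to $\phi=(Gf')_w$. Here $\partial_w\phi=-G_{ww}\phi$ and $\partial_w^2\phi=2G_{ww}^2\phi$, and $\phi$ changes by a factor $1+O(\la)$ as $V_w$ varies. By \eqref{norms}, $\|M^*f\|$ and $\|Gf'\|$ are $O(\la^{-1})$. So the Cauchy--Schwarz inequality gives
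$$
(f,(\bbE G-M)f')=\sigma^2\sum_w\overline{(M^*f)_w}\ \bbE\big((G_{ww}-\fm)(Gf')_w\big)+O(\la).
$$
In the same way, \eqref{var} allows us to replace $G_{ww}$ by its mean, at the cost $O(\la^c)$. Let $b$ be the diagonal matrix with entries $b_w=\bbE G_{ww}-\fm$. They depend only on $w_1$ and are $O(1)$. We have shown that
\begin{equation}\label{sce}
\|\bbE G-M-\sigma^2Mb\,\bbE G\|_*\preceq\la^c .
\end{equation}

Let $\vartheta:=\sigma^2\|b\|_\Pi$, so that $\vartheta\preceq1$. From \eqref{sce} we get $\|\bbE G-M\|_*\preceq\vartheta+\la^c$. Insert this back in \eqref{sce} and take a diagonal entry:
$$
b_x=M_{xx}-\fm+\sigma^2\sum_wM_{xw}b_wM_{wx}+O(\vartheta^2+\la^c).
$$
By \eqref{M1} and \eqref{M2}, $|b_x|\preceq\vartheta^2+\la^c$ when $\operatorname{dist}(x_1)\ge\ell$. By \eqref{reg2}, the other layers contribute $O(\la^2\ell^3)=O(\la^{1/2})$ to $\vartheta$. Therefore
$$
\vartheta\le C\delta^{-C}(\vartheta^2+\la^c).
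$$
This holds for every $\sigma\in[-\la\om^2,0]$. The quantity $\vartheta$ is continuous in $\sigma$ and vanishes at $\sigma=0$, so it stays below the smaller root of the quadratic. Hence $\vartheta\preceq\la^c$ and $\|\bbE G-M\|_*\preceq\la^c$. Together with \eqref{var} and \eqref{M1}, this proves the proposition.
\end{proof}

\subsection{The second moment}

\begin{prop}\label{Teq}
If $F$ is deterministic and $\|F\|_\Pi\preceq1$, then $\Var\Tr FQ\preceq\la^2N^{2(d-1)}$, and
$$
\bbE\Tr FQ=\Gamma\Tr FMP_0M^*+\sigma^2\sum_w(M^*FM)_{ww}\,\bbE Q_{ww}+O(\la^cN^{d-1}).
$$
\end{prop}

\begin{proof}
On $\cO$, the matrices $G$, $Q$, $QFM$, $QFG$, $G^*FQ$ and $G^*FM$ have norm $\|\cdot\|_*\preceq1$, so their entries are $O(1)$. This remains true as one entry of $V$ varies. We have
$$
\partial_wQ=-G\delta_w\delta_w^TQ-Q\delta_w\delta_w^TG^* .
$$
Thus $\partial_w\Tr FQ=O(1)$, and the variance is $O(\la^2|\Lambda|)$. Since $L\le N^{d-1}$, the first claim follows.

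By \eqref{res},
$$
\Tr FQ=\Gamma\Tr FMP_0G^*-\sum_w(V_w+\sigma^2\fm)(QFM)_{ww}.
$$
Apply \eqref{ibp} to $\phi=(QFM)_{ww}$. We have $\partial_w\phi=-G_{ww}\phi-Q_{ww}(G^*FM)_{ww}$ and $\partial_w^2\phi=O(1)$. Hence
\begin{align*}
\bbE\Tr FQ={}&\Gamma\,\bbE\Tr FMP_0G^*+\sigma^2\sum_w\bbE\big(Q_{ww}(G^*FM)_{ww}\big)\\
&+\sigma^2\sum_w\bbE\big((G_{ww}-\fm)(QFM)_{ww}\big)+O(\la^3|\Lambda|).
\end{align*}
Recall that $\la^2|\Lambda|\preceq N^{d-1}$. By Proposition \ref{local}, the third term is $O(\la^cN^{d-1})$, including the $O(\ell)$ layers near the faces. The first two terms involve $G^*$ only through
$$
(G^*FM)_{ww}=(G\delta_w,FM\delta_w),\qquad\|FM\delta_w\|_\Pi\preceq1 .
$$
By Proposition \ref{local} again, we can replace $G^*$ by $M^*$ in both, with a total error $O(\la^cN^{d-1})$.
\end{proof}

\subsection{Proof of Theorem \ref{fixed}}

Let $F$ have the entries $F_{x,x+n}=\phi(x_1)/L$, and no others, where $|\phi|\le1$ is arbitrary. Then $\|F\|_\Pi\preceq1$ and $\Tr FQ=L^{-1}\sum_x\phi(x_1)Q_{x+n,x}$. By the variance bound in Proposition \ref{Teq}, it suffices to identify the mean.

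The mean $\bbE Q_{x+n,x}$ does not depend on $x'$. Let $U_n(y):=\bbE Q_{x+n,x}/(\pi\rho)$, where $x_1=\lceil Ly\rceil$. By \eqref{rho} and Lemma \ref{lmapr}, $U_n=O(1)$. Take the supremum over $\phi$ in Proposition \ref{Teq}, and use \eqref{M3} and \eqref{M4}. We obtain
\begin{equation}\label{Un}
\int_0^1\Big|U_n(y)-\Big[e^{ik\cdot n}\Big(B(y,k)+\int_0^1\cK(y,y',k)U_0(y')\,dy'\Big)\Big]\Big|\,dy\preceq\la^c .
\end{equation}
By symmetry and \eqref{mass}, the kernel $[\cK]$ has norm at most $\nu/(\nu+\chi)$ on $L^1(0,1)$. Comparing \eqref{Un} for $n=0$ with \eqref{mild}, we get
$$
\big\|U_0-[W^{(\chi)}]\big\|_{L^1}\preceq\frac{\nu+\chi}\chi\,\la^c\preceq\la^c .
$$
Now \eqref{Un} and \eqref{mild} give $\|U_n-[e^{ik\cdot n}W^{(\chi)}]\|_{L^1}\preceq\la^c$ for general $n$. \qed

\appendix

\section{Proof of Lemma \ref{lmreg}}\label{appA}

\subsection{An oscillatory sum}

Let $\eps\in(0,4d)$ and $h\in(0,1)$. We call $k'$ \emph{singular} if $\min\{|t|,|4-t|,|\fc|\}<h$. Otherwise we call it \emph{propagating} if $0<t<4$, and \emph{evanescent} if not. Each class meets any line parallel to an axis in a bounded number of intervals. Since $\Psi\ge h^{-3/4}$ on the singular set,
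\begin{equation}\label{sing}
1_{\rm sing}\,|t(4-t)|^{-1/2}\le C\,1_{\rm sing}\Psi^{2/3}\le Ch^{1/4}\Psi .
\end{equation}

\begin{lemma}\label{vdc}
For any real $p$ with $|p|\ge1$, any $x'\in\bbZ^{d-1}$, and any function $A$ of class $C^1$ on the propagating set,
$$
\Big|\Av\,1_{\rm prop}A\,e^{ip\theta_0+ik'\cdot x'}\Big|\le Ch^{-2}\Big(|p|^{-1/2}+\frac{|p|^{1/2}}N\Big)\sup\big(|A|+|\nabla A|\big).
$$
The same holds for the integral in $dk'$, with $N=\infty$.
\end{lemma}

\begin{proof}
Fix $k_3,\dots,k_d$. Then $\cos\theta_0+\cos k_2=\fc$ is constant, and differentiating twice gives
$$
\partial_{k_2}^2\theta_0=-\fc\,\frac{1-\cos k_2\cos\theta_0}{\sin^3\theta_0}.
$$
Since $1-|\cos\theta_0|\ge\frac12\sin^2\theta_0$, this derivative has a constant sign on the propagating set, and its modulus lies between $h/2$ and $Ch^{-3/2}$.

Van der Corput's inequality \cite[Theorem 5.9]{Tit} states that if $u\le|f''|\le Ku$ on an interval of length at most $N$, then the sum of $e^{2\pi if(j)}$ over the integers of the interval is at most $C(KNu^{1/2}+u^{-1/2})$. Apply it with $k_2=2\pi j/N$, $u=\pi|p|h/N^2$ and $K=Ch^{-5/2}$, and sum by parts to include $A$. The bound for the integral follows by letting $N\to\infty$.
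\end{proof}

\subsection{The set of regular energies}

Let $\hat\Pi(k)=|e(k)-\eps-i\eta_0|^{-1}$, and let $K_\eps(x)=\int e^{ik\cdot x}\hat\Pi(k)\,dk$ for $x\in\bbZ^d$. By \eqref{shell},
$$
K_\eps(x)=\int_0^{4d}\frac{F_{\eps'}(x)\,d\eps'}{|\eps'-\eps-i\eta_0|},\qquad F_{\eps'}(x):=\int_{0<t<4}\frac{e^{ik'\cdot x'}\cos(\theta_0x_1)}{2\pi\sin\theta_0}\,dk',
$$
where $t$ and $\theta_0$ now correspond to $\eps'$. Let $|x|_\infty\ge\la^{-1/d}$. As $F_{\eps'}$ is invariant under permutations of the coordinates, we can assume that $|x_1|=|x|_\infty$. By \eqref{sing} and Lemma \ref{vdc},
$$
|F_{\eps'}(x)|\le Ch^{1/4}\int\Psi\,dk'+Ch^{-C}\la^{1/(2d)} .
$$
For every $k'$ we have $\int_0^{4d}\Psi\,d\eps\le C$. Choose for $h$ a small power of $\la$, and let $S_\eps$ be the supremum of $|K_\eps(x)|$ over $|x|_\infty\ge\la^{-1/d}$. We conclude that
$$
\int_0^{4d}\Big(\Av\Psi+\int\Psi\,dk'+\frac{K_\eps(0)+\la^{-c}S_\eps}{\log\la^{-1}}\Big)d\eps\le C .
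$$
Define $\cE$ as the set of $\eps\in[\delta,4d-\delta]$ where the integrand is at most $\delta^{-1}$. Its complement has measure at most $C\delta$. For $\eps\in\cE$, we have $|K_\eps|\le K_\eps(0)$ and $\sum_x|K_\eps(x)|^2\le K_\eps(0)/\eta_0$. Therefore
\begin{equation}\label{K4}
\sum_x|K_\eps(x)|^4\le C\la^{-1}K_\eps(0)^4+S_\eps^2K_\eps(0)/\eta_0\preceq\la^{-2+c}.
\end{equation}

\subsection{Bounds on $\Pi$}

Extend functions on $\Lambda$ to functions on $\bbZ/(2L+2)\bbZ\times(\bbZ/N\bbZ)^{d-1}$ that are odd in $x_1$. Then $\Pi$ is the Fourier multiplier $\hat\Pi$. The dual lattice has spacing at most $C\eta_0$, and $\hat\Pi$ changes by a bounded factor over such distances. So averages over the dual lattice of products of values of $\hat\Pi$ are bounded by a constant times the corresponding integrals.

This gives $\Pi_{xx}\le CK_\eps(0)$, which completes \eqref{reg1}. On the dual lattice $|\sin(lk_1)|\le\operatorname{dist}(l)|\sin k_1|$, so
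$$
\|1_l\Pi1_l\|\le C\operatorname{dist}(l)^2\sup_t\int\frac{(\sin^2k_1+L^{-2})\,dk_1}{|2-2\cos k_1-t-i\eta_0|}\preceq\operatorname{dist}(l)^2 .
$$

Finally, let $\|f\|=1$ and $u=\Pi^{1/2}f$. Let $*$ be the normalized convolution on the dual lattice, and $\Xi=\hat\Pi*\hat\Pi$. By the Cauchy--Schwarz inequality,
$$
|\hat u*\hat u|^2\le\Xi\cdot\big(|\hat f|^2*|\hat f|^2\big),\qquad|\hat u*\hat u|\le\|u\|^2\le\la^{-2}.
$$
By the Parseval identity, $\|u\|_{\ell^4}^4$ is the average of $|\hat u*\hat u|^2$. The average of $\Xi^2$ is bounded by a constant times \eqref{K4}. Use the first inequality where $\Xi\le\Xi_0$, and the second, with Chebyshev's inequality, elsewhere. This gives
$$
\|u\|_{\ell^4}^4\preceq\Xi_0+\la^{-4}\,\Xi_0^{-2}\la^{-2+c}.
$$
The choice $\Xi_0=\la^{-2+c/3}$ completes \eqref{reg2}. \qed

\section{Proof of Proposition \ref{propM}}\label{appB}

We keep the three classes of $k'$ from Appendix \ref{appA}. The parameter $h\ge\la^{1/4}$ will be chosen at the end.

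\subsection{The method of images}

We have $M_{xw}=\Av e^{ik'\cdot(x'-w')}M_{k'}(x_1,w_1)$, where $M_{k'}$ is symmetric and even in $k'$. In the rest of this appendix, $x$ and $w$ denote points of $\{1,\dots,L\}$. Let
$$
z=t+i\eta+\sigma^2\fm,\qquad\theta=\theta(z),\qquad\zeta=e^{i\theta},\qquad r=\frac{\beta-\zeta}{1-\beta\zeta}.
$$
The matrix $M_{k'}$ is the Green function of $-\Delta-z$ in one dimension, with the conditions $f(0)=\beta f(1)$ and $f(L+1)=\beta f(L)$. Let $w_j=jL+w$ for even $j$, and $w_j=(j+1)L+1-w$ for odd $j$. Using $\zeta+r=\beta(1+r\zeta)$, one checks that
\begin{equation}\label{img}
M_{k'}(x,w)=\frac i{2\sin\theta}\sum_{j\in\bbZ}r^{|j|}\zeta^{|x-w_j|},\qquad M_{k'}(x,1)=\frac{i(1+r\zeta)}{2\sin\theta}\sum_{j\ge0}r^j\zeta^{x_j-1}.
\end{equation}
The second formula follows from the first and $x_{-1-j}=1-x_j$.

The point $\zeta$ lies in the upper half of the unit disc, and $\im\beta^{-1}=-\Gamma/|\beta|^2$. So $|1-\beta\zeta|\ge\Gamma/|\beta|$. Furthermore,
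\begin{equation}\label{rid}
|1-\beta\zeta|^2-|\beta-\zeta|^2=(1-|\beta|^2)(1-|\zeta|^2)+4\Gamma\im\zeta .
\end{equation}
As $|\beta|^2-1\le\Gamma^2$, we get $|r|^2\le1+|\beta|^2(1-|\zeta|^2)\le e^{C\im\theta}$. At $\zeta=e^{i\theta_0}$ we have $|1-\beta\zeta|^2=2\Gamma(R+\sin\theta_0)$. There \eqref{rid} and $1+r\zeta=(1-\zeta^2)/(1-\beta\zeta)$ give
\begin{equation}\label{rg}
|r|^2=1-\fg,\qquad\Gamma|1+r\zeta|^2=\fg\sin\theta_0 .
\end{equation}

We have $\eta\le\im z=2\sin(\re\theta)\sinh(\im\theta)$, $4\sin^2\theta=z(4-z)$, and $|z-t|\preceq\eta$. Since $\theta$ is bounded, it follows that
\begin{equation}\label{theta}
\im\theta\ge\frac{c\eta}{|\sin\theta|}\ge c\eta,\qquad\frac1{|\sin\theta|}\preceq|t(4-t)|^{-1/2}.
\end{equation}
Also $|x-w_j|\ge\max\{|x-w|,(|j|-1)L\}$. Hence
\begin{equation}\label{term}
|r|^{|j|}|\zeta|^{|x-w_j|}\le Ce^{-\frac14\im\theta\,|x-w_j|}\,e^{-c\eta L|j|}.
\end{equation}
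Since $(\eta L)^{-1}\preceq1$, the last factor, times any fixed power of $|j|$, has sum $O(1)$. In particular the series \eqref{img} converge.

\subsection{Singular and evanescent modes}

By \eqref{theta} and \eqref{term},
$$
|M_{k'}(x,w)|\preceq\frac1{|\sin\theta|},\qquad\sum_w|M_{k'}(x,w)|^2\preceq\frac1{|\sin\theta|^2\im\theta}\preceq\frac{\la^{-2}}{|\sin\theta|}.
$$
By \eqref{sing} and \eqref{reg1}, the singular modes therefore contribute $O(h^{1/4})$ to \eqref{M1}, \eqref{M3} and \eqref{M4}, and $O(\la^{-2}h^{1/4})$ to \eqref{M2}. They also contribute $O(h^{1/4})$ to $\fm$ and to the kinetic terms, because $B\le1$ and $\int\cK\,dy'\le1$.

For evanescent modes, $\im\theta\ge ch$ and $|\sin\theta|\ge ch$. So $\sum_w|M_{k'}(x,w)|^2\preceq h^{-3}$. They contribute $O(h^{-3})$ to \eqref{M2}, and $O(\la^2h^{-3})$ to \eqref{M3} and \eqref{M4}. In \eqref{M1}, their terms with $j\ne0$ are $O(h^{-1}e^{-ch\ell})$.

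\subsection{Propagating modes}

On the propagating set,
\begin{equation}\label{exp}
\theta=\theta_0+\frac{i\eta+\sigma^2\fm}{2\sin\theta_0}+O(h^{-C}\la^4),\qquad\nabla(\theta-\theta_0)=O(h^{-C}\la^2),
\end{equation}
and $r$ is a function of $\zeta$ with derivative $O(1)$. Insert \eqref{img} in any of the four expressions. We get a sum, over one or two image indices $j,j'$, of terms
$$
\Av\,1_{\rm prop}A\,e^{ip\theta_0}.
$$
Here $p$ is a path length, or the sum or difference of two path lengths, so that $|p|\le C(1+|j|+|j'|)L$. By \eqref{term} and \eqref{exp},
$$
|A|+|\nabla A|\preceq h^{-C}(1+|j|+|j'|)\,e^{-c\eta L(|j|+|j'|)} .
$$
By Lemma \ref{vdc} and $N\ge L$, all the terms with $|p|\ge\ell$ add up to $O(h^{-C}\la^{1/4})$.

In the remaining terms we shall replace $\Av$ by the integral in $dk'$. The functions concerned have variation $O(h^{-C})$ on every line parallel to an axis. Treating one coordinate at a time, we see that the error is $O(h^{-C}/N)$.

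\emph{Proof of \eqref{M1}.} For $j\neq0$ we have $p=|x-x_j|\ge\ell$. In the term $j=0$, on the propagating and evanescent sets, we replace $\theta$ by $\theta(t+i0)$, at the cost $O(h^{-C}\la^2)$. This gives a Riemann sum for $\fm$.

\emph{Proof of \eqref{M2}.} The inner sum equals $\Av M_{k'}(x,w)^2$. Here $p=|x-w_j|+|x-w_{j'}|$, which is at least $\ell$ unless $|x-w|<\ell$. The propagating modes thus contribute $O(h^{-C}(L\la^{1/4}+\ell))$.

\emph{Proof of \eqref{M3}.} The inner sum equals $\Av e^{ik'\cdot n'}M_{k'}(x+n_1,w)\overline{M_{k'}(x,w)}$, and
$$
p=|x+n_1-w_j|-|x-w_{j'}| .
$$
Let $j\ne j'$. Up to an error $|n_1|$, the number $p$ equals $\pm(w_j-w_{j'})$ or $\pm(2x-w_j-w_{j'})$. The first expression is a non-zero multiple of $2L$, or has slope $\pm2$ in $w$. The second has slope $\pm2$ in $x$. So $|p|<\ell$ for at most $C\ell L$ of the $L^2$ pairs $(x,w)$. Since $L\sigma^2\preceq1$, these interference terms contribute $O(h^{-C}\la^{1/4})$ to \eqref{M3}.

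Let $j=j'$. Apart from at most $CL$ pairs, $p=n_1\operatorname{sgn}(x-w_j)$. By \eqref{exp} and $L\sigma^2\im\fm=\nu$, we have $2L\im\theta=\alpha+O(h^{-C}\la^2)$. Also $|x-w_j|/L$ differs from $|y-y'_j|$ by at most $1/L$. Using \eqref{rg}, these terms add up to
$$
L\sigma^2\int_{\rm prop}\frac{dk'}{4\sin^2\theta_0}\sum_j(1-\fg)^{|j|}e^{-\alpha|y-y'_j|}\,e^{ik'\cdot n'+i\theta_0n_1\operatorname{sgn}(y-y_j')}+O(h^{-C}\la^2).
$$
By \eqref{shell} and \eqref{BK}, this is the propagating part of $[e^{ik\cdot n}\cK]$.

\emph{Proof of \eqref{M4}.} We use the second formula in \eqref{img}. Now $p=x_j-x_{j'}+(-1)^jn_1$. For $j\ne j'$, we have $|p|<\ell$ for at most $C\ell$ values of $x$. By \eqref{rg}, the terms with $j=j'$ add up to
$$
\int_{\rm prop}\frac{\fg\,dk'}{4\sin\theta_0}\sum_{j\ge0}(1-\fg)^je^{-\alpha y_j}\,e^{ik'\cdot n'+i(-1)^j\theta_0n_1}+O(h^{-C}\la^2).
$$
This is the propagating part of $\pi\rho[e^{ik\cdot n}B]$.

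Altogether, the error is $O(h^{1/4}+h^{-C}\la^{1/4})$ in \eqref{M1}, \eqref{M3} and \eqref{M4}, and $\la^{-2}$ times this in \eqref{M2}. Taking for $h$ a small power of $\la$, depending only on $d$, ends the proof. \qed

\end{document}
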